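\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\lk}{\operatorname{lk}}

\title{Triangulated 4-manifolds can have cubically many faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\"uhnel's generalized Heawood inequality bounds the second Betti number of a triangulated 4-manifold by a cubic polynomial in the number of vertices, and only sporadic triangulations are known to attain it. We construct simply-connected combinatorial 4-manifolds with $24q$ vertices and second Betti number $8q^3-16q^2+12q-2$. Hence the inequality is sharp up to a constant factor, and the maximal number of facets of a 4-manifold with $n$ vertices has order $n^3$. We also prove that for every $k$, the $k$-th Betti number can have order $n^{k+1}$ in each sufficiently large dimension.
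\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Let $b_k(d,n)$ denote the maximum of the $k$-th rational Betti number $\beta_k$ over all simplicial complexes with $n$ vertices which triangulate a closed connected $d$-manifold. Counting $k$-simplices gives $b_k(d,n)\le\binom{n}{k+1}$. This paper is concerned with whether manifolds come anywhere near this bound.

\begin{problem}\label{problem}
For fixed $k\ge1$ and $d\ge2k$, does $b_k(d,n)$ have order $n^{k+1}$?
\end{problem}

Problem \ref{problem} asks whether the generalized Heawood inequalities
\[
\binom{2k+1}{k+1}\beta_k\le\binom{n-k-2}{k+1}\quad(d=2k),\qquad
\binom{d+2}{k+1}\beta_k\le\binom{n-d+k-2}{k+1}\quad(d>2k)
\]
proposed by K\"uhnel \cite{K1}, \cite[Conjecture 18]{L} are sharp up to a constant factor. We refer to \cite[Section 4.3]{KN2} and \cite{K2} for the work on proving them. For surfaces, the answer is yes by the minimal triangulations of Ringel \cite{R} and Jungerman and Ringel \cite{JR}.

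The first case with $k\ge2$ is that of 4-manifolds. Here K\"uhnel \cite{K1} proved $10(\chi-2)\le\binom{n-4}{3}$, with equality if and only if any three vertices span a triangle. Such triangulations are tight, and hence Golod by the theorem of Iriye and Kishimoto \cite{IK}. To our knowledge, the only examples are the boundary of the 5-simplex, the 9-vertex $\CP^2$ of K\"uhnel and Banchoff \cite{KB} and the 16-vertex $K3$ surface of Casella and K\"uhnel \cite{CK}. Their connected sums have $\beta_2$ linear in $n$. A 4-manifold of fixed Euler characteristic has only $O(n^2)$ faces, and we have not found in the literature any family of triangulated 4-manifolds with more than quadratically many faces.

Two nearby lines of work do not bear on this question. The small triangulations of Spreer and Tobin \cite{ST} are generalized triangulations, in which different simplices may have the same vertices. In the problem of embedding a skeleton of a simplex into a manifold \cite{DS,PT}, the ambient manifold can be triangulated compatibly \cite{AP}, but the number of additional vertices is not controlled.

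Our main result is:

\begin{theorem}\label{main}
For every odd integer $q>400$, there is a simply-connected closed combinatorial 4-manifold $M_q$ with $24q$ vertices such that
\[
\beta_2(M_q)=8q^3-16q^2+12q-2.
\]
\end{theorem}

This settles Problem \ref{problem} for $k=2$ in all dimensions, and determines the order of the face numbers in dimension four.

\begin{corollary}\label{faces}
For every $d\ge4$, we have $b_2(d,n)=\Theta(n^3)$. For $i=2,3,4$, the maximal number of $i$-simplices of a triangulated closed 4-manifold with $n$ vertices is $\Theta(n^3)$.
\end{corollary}

It also gives the order of the size of minimal triangulations for a standard family of 4-manifolds, in analogy with the $\Theta(g^{1/2})$ vertices needed for a surface of genus $g$.

\begin{corollary}\label{minimal}
The least number of vertices of a simplicial complex homeomorphic to the connected sum of $g$ copies of $\CP^2\#\overline{\CP^2}$ is $\Theta(g^{1/3})$.
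\end{corollary}

For the other Betti numbers, a second construction settles Problem \ref{problem} in all but finitely many dimensions.

\begin{theorem}\label{higher}
For every $k\ge1$, there is $d_0(k)$ such that $b_k(d,n)=\Theta(n^{k+1})$ for each $d\ge d_0(k)$.
\end{theorem}

We do not obtain the optimal constants: Theorem \ref{main} gives about $n^3/1728$, while the upper bound is about $n^3/60$. The range $k\ge3$, $2k\le d<d_0(k)$ is not treated either.

Let us outline the proof of Theorem \ref{main}. To kill Massey products, Iriye and Kishimoto \cite{IK} interpolate simplicial maps $h^i$ from a complex $K$ into a join by a single higher homotopy on the prism $K\otimes\Delta^p$, given by $(v,i)\mapsto h^i(v)$. They use the induced operator on chains, and our building blocks can be described as images of maps of the same form. The point is that such a homotopy creates no vertices. So if $K$ is a 2-complex of size $q^3$ and the $h^i$ are maps to three graphs with $O(q)$ vertices, then $K\otimes\Delta^2$ can sweep out order $q^3$ four-dimensional simplices on $O(q)$ vertices. In Section \ref{prisms}, we assemble eight such images, in the pattern of an octahedron, into a complex $X$. In Section \ref{links}, we show that $X$ is a manifold away from $6q^2$ edges whose links are tori. In Section \ref{proof main}, we repair these edges at the cost of $12q$ vertices. Theorem \ref{higher} is proved in Section \ref{proof higher} by means of hyperplane arrangements.

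\section{Higher prisms in a join}\label{prisms}

In this section, we construct the complex $X$. We write simplices as words in their vertices, $K\star L$ for the join, and $\lk_K(\sigma)$ for the link. If the vertices of $K$ and $L$ are ordered, then $K\otimes L$ denotes the usual triangulation of $|K|\times|L|$. Its simplices are the chains in $V(K)\times V(L)$ which project to simplices of both factors.

Let $G_1,G_2,G_3$ be ordered graphs. A \emph{square} is a cell $\sigma_1\times\sigma_2\times\sigma_3$ of $G_1\times G_2\times G_3$ in which two factors are edges and one is a vertex. For a set $Z$ of squares, let $K(Z)\subset G_1\otimes G_2\otimes G_3$ be the subcomplex triangulating their union, ordered by a linear extension of the product order. Let $h^i\colon K(Z)\to G_i$ be the projection, and let $\Delta^2$ have vertices $1<2<3$. The following map is the analogue of the homotopy $H_I$ of \cite[Section 2]{IK}. The description of its image is a form of the Cayley trick \cite{HRS}.

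\begin{lemma}\label{image}
The assignment $(v,i)\mapsto h^i(v)$ is a simplicial map
\[
H_Z\colon K(Z)\otimes\Delta^2\to G_1\star G_2\star G_3.
\]
The facets of its image are the 4-simplices $\sigma_1\sqcup\sigma_2\sqcup\sigma_3$ with $\sigma_1\times\sigma_2\times\sigma_3\in Z$.
\end{lemma}

\begin{proof}
A simplex lying over the square $\sigma_1\times\sigma_2\times\sigma_3$ is sent into $\sigma_1\sqcup\sigma_2\sqcup\sigma_3$. Conversely, let $\sigma_i,\sigma_j$ with $i<j$ be the two edges, and let $v_0<v_1<v_2$ be the triangle of this square in which the $i$-th coordinate changes first. Take the maximal chain in $\{v_0,v_1,v_2\}\times\{1,2,3\}$ which passes from $v_0$ to $v_1$ at level $i$ and from $v_1$ to $v_2$ at level $j$. It is sent onto $\sigma_1\sqcup\sigma_2\sqcup\sigma_3$.
\end{proof}

Our choice of squares imitates the classical triangulations of surfaces by complete tripartite graphs \cite{RY}, whose triangles can be described by prescribing the sum of three labels. Fix an odd integer $q>400$. Consider the tetrahedron with vertices $0,1,2,3$, and orient its faces as its boundary:
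\[
123,\qquad032,\qquad013,\qquad021.
\]
For an edge $ab$ and $y\in\Z/q$, let $[ab;y]$ denote $ab$ with the label $y_{ab}=y$, subject to $[ab;y]=[ba;-y]$. The edge $0i$ and its opposite edge are said to have \emph{color} $i$. Let $G_i$ be the complete bipartite graph whose two parts are the $q$ labelled copies of each edge of color $i$.

For $\epsilon=\pm1$, an \emph{$\epsilon$-labelling} is a choice of labels on five of the six edges such that
\begin{equation}\label{flux}
y_{ab}+y_{bc}+y_{ca}=\epsilon
\end{equation}
for both of the oriented faces $abc$ all of whose edges are labelled. It specifies an edge in two of the graphs $G_i$ and a vertex in the third, that is, a square. Let $Z_\epsilon$ be the set of these $6q^3$ squares.

Take two copies $G_i^+,G_i^-$ of each $G_i$, with vertices $[ab;y]^\pm$. For $s=(s_1,s_2,s_3)\in\{\pm\}^3$, let $X_s\subset G_1^{s_1}\star G_2^{s_2}\star G_3^{s_3}$ be the image of $H_{Z_\epsilon}$ for $\epsilon=s_1s_2s_3$. We define
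\[
X=\bigcup_{s\in\{\pm\}^3}X_s.
\]
By Lemma \ref{image}, the facets of $X_s$ are the $s_1s_2s_3$-labellings. So $X$ is a pure 4-dimensional complex with $12q$ vertices and $48q^3$ facets. We call $[ab;y]^\pm$ a \emph{base vertex} if $a,b\in\{0,1,2\}$. Note that every edge of $G_i^\pm$ contains exactly one base vertex.

\begin{lemma}\label{symmetry}
The following are automorphisms of $X$:
\begin{enumerate}
\item the translations $[ab;y]^\pm\mapsto[ab;y+x_b-x_a]^\pm$ for $(x_0,\ldots,x_3)\in(\Z/q)^4$;
\item the even permutations of $0,1,2,3$;
\item the exchange of $G_i^+$ and $G_i^-$ for two colors $i$.
\end{enumerate}
They generate a group which is transitive on vertices, and its subgroup preserving the set of base vertices is transitive on that set.
\end{lemma}

\begin{proof}
Each of these maps preserves the system \eqref{flux} and the product $s_1s_2s_3$. Transitivity is immediate, where for base vertices we use the cyclic permutations of $0,1,2$.
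\end{proof}

\begin{lemma}\label{pi1}
The complex $X$ is simply-connected.
\end{lemma}

\begin{proof}
Let $I_s$ be the complex consisting of the sets of vertices of $X_s$ whose underlying edges are distinct and form a forest. Any labels on a spanning tree of the tetrahedron extend to an $\epsilon$-labelling by solving \eqref{flux} on two faces. So $I_s$ is a subcomplex of $X_s$, and it contains all edges of $X_s$. As $I_s$ is the independence complex of a matroid of rank three, it is homotopy equivalent to a wedge of 2-spheres \cite{B1}. Then $X_s$ is simply-connected.

The intersection $X_s\cap X_{s'}$ is empty if $s'=-s$, and otherwise its 1-skeleton is a connected complete multipartite graph. By the nerve theorem \cite{B2}, a cover by simply-connected subcomplexes whose pairwise intersections are empty or connected has a nerve with the same fundamental group. Here the nerve is that of the eight facets of the octahedron, which is homotopy equivalent to $S^2$.
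\end{proof}

\section{The links of $X$}\label{links}

In this section, we determine the vertex links of $X$. Let $C$ and $D$ be cycles with vertices $c_i$ and $d_i$ for $i\in\Z/4q$. The 3-sphere $C\star D$ has facets $c_ic_{i+1}d_jd_{j+1}$. For $p\in\Z/4q$ with $p\equiv2\pmod4$, let $V_p$ be the subcomplex generated by the facets with $j-i\in\{p-1,p,p+1\}$. Every facet with $j\not\equiv i\pmod 4$ belongs to exactly one $V_p$. When $p$ is understood, we write $d_i'=d_{i+p}$.

\begin{lemma}\label{solid torus}
The complex $V_p$ is a solid torus, and its boundary $T_p$ has the triangles
\begin{equation}\label{torus}
c_ic_{i+1}d'_{i-1},\qquad c_ic_{i+1}d'_{i+2},\qquad d'_id'_{i+1}c_{i-1},\qquad d'_id'_{i+1}c_{i+2}
\end{equation}
for $i\in\Z/4q$. Every 4-cycle in $V_p$ is null-homotopic in $V_p$.
\end{lemma}

\begin{proof}
The complex $V_p$ is the union over $i$ of the joins of the edge $c_ic_{i+1}$ with the path $d'_{i-1},d'_i,d'_{i+1},d'_{i+2}$. Letting $i$ range over $\Z$, we get an infinite cyclic cover. There, the $i$-th of these 3-balls meets the union of the preceding ones in a boundary disc, the join of $c_i$ with the path $d'_{i-1},d'_i,d'_{i+1}$. So the cover is a contractible 3-manifold. Then $V_p$ is a compact aspherical 3-manifold in $S^3$ with fundamental group $\Z$, hence a solid torus. The triangles lying in just one facet are those in \eqref{torus}. Finally, the index changes by at most two along an edge, so a 4-cycle lifts to a closed path in the cover.
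\end{proof}

\begin{proposition}\label{link}
The link of a vertex $v$ of $X$ is isomorphic to the complex obtained from $C\star D$ by replacing each $V_p$ with a cone $w_p\star T_p$. The $w_p$ correspond to the neighbors of $v$ of the same color as $v$. If $v$ is a base vertex, then the isomorphism can be chosen so that the $c_i$ are the base vertices in the link.
\end{proposition}

\begin{proof}
By Lemma \ref{symmetry}, we may assume $v=[01;0]^+$. Using $\Z/4q\cong\Z/4\times\Z/q$, we put $w_p=[23;p]^+$ and
\[
\begin{array}{c|cccc}
i\bmod4&0&1&2&3\\\hline
c_i&[12;i]^+&[02;i]^+&[12;i]^-&[02;i]^-\\
d_i&[03;i]^+&[13;i]^+&[03;i]^-&[13;i]^-
\end{array}
\]
The four complexes $X_s$ containing $v$ correspond to the pairs of consecutive columns $\rho,\rho+1$ for $\rho\in\Z/4$, and then $\epsilon=(-1)^\rho$. A facet of $\lk_{X_s}(v)$ consists of four of the five vertices $w_p,c_i,c_{i'},d_j,d_{j'}$, where $i\equiv j\equiv\rho$ and $i'\equiv j'\equiv\rho+1\pmod4$. Since $y_{01}=0$, the four equations \eqref{flux} are
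\[
y_{02}-y_{12}=\epsilon,\quad y_{13}-y_{03}=\epsilon,\quad y_{12}+p-y_{13}=\epsilon,\quad y_{03}-p-y_{02}=\epsilon.
\]
We have $(y_{12},y_{02},y_{03},y_{13})=(i,i',j,j')$ for $\rho$ even, and $(i',i,j',j)$ for $\rho$ odd. In both cases the equations become, up to order,
\[
i'=i+1,\qquad j'=j+1,\qquad j'-i=p-1,\qquad j-i'=p+1.
\]
They hold modulo $4$ automatically, so we may read them in $\Z/4q$. A facet is subject to the two equations which do not involve the omitted vertex. Omitting $w_p$ gives $c_ic_{i+1}d_jd_{j+1}$ with $j\equiv i\pmod4$. Omitting $d_j,d_{j'},c_i,c_{i'}$ gives the joins of $w_p$ with the four kinds of triangles in \eqref{torus}, respectively.
\end{proof}

Thus every vertex has $9q$ neighbors, and $X$ has $54q^2$ edges. The $6q^2$ edges of the graphs $G_i^\pm$ have tori as links. All other edges have 2-spheres as links, because the link of $c_i$ or $d_i$ in $C\star D$ changes only by replacing discs with the cones on their boundaries.

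We will compress the tori along the following slice of $V_p$. Let $B_p\subset V_p$ be generated by
\[
c_1c_2d'_1d'_2,\qquad c_1c_2d'_0d'_1,\qquad c_0c_1d'_1d'_2,\qquad c_2c_3d'_1d'_2,\qquad c_1c_2d'_2d'_3.
\]
This is a 3-ball, since it is a tetrahedron with another one stacked on each face. We call $c_1d'_1$ and $c_2d'_2$ its \emph{diagonals}. Let $E_p\subset\partial B_p$ be the union of the two disjoint discs
\[
c_0c_1d'_1\cup d'_0c_1d'_1\qquad\text{and}\qquad c_3c_2d'_2\cup d'_3c_2d'_2,
\]
and let $A_p$ be the annulus formed by the other eight triangles of $\partial B_p$, namely
\[
c_1c_2d'_0,\quad c_2d'_0d'_1,\quad c_0c_1d'_2,\quad c_0d'_1d'_2,\quad c_2c_3d'_1,\quad c_3d'_1d'_2,\quad c_1c_2d'_3,\quad c_1d'_2d'_3.
\]
By \eqref{torus}, $A_p=B_p\cap T_p$. It consists of the simplices of $B_p$ containing no diagonal, and all eight vertices of $B_p$ lie on $\partial A_p=\partial E_p$.

\begin{lemma}\label{meridian}
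The two components of $\partial E_p$ are essential 4-cycles in $T_p$, and the complex
\[
V_p'=B_p\cup\bigl(w_p\star(\overline{T_p-A_p}\cup E_p)\bigr)
\]
is a solid torus with boundary $T_p$ in which they are meridians.
\end{lemma}

\begin{proof}
The cycle $C\subset T_p$ meets $A_p$ in the path $c_0,c_1,c_2,c_3$, and crosses from one boundary component to the other exactly once, along $c_1c_2$. So the components of $E_p$ are meridian discs of $V_p$, and they cut it into $B_p$ and another ball. Replacing the latter with the cone on its boundary, we get $V_p'$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof main}

In this section, we turn $X$ into a manifold. For each base vertex $v$, we will choose four consecutive vertices on the cycle of base vertices in $\lk_X(v)$. The complex in Proposition \ref{link} is invariant under shifting the indices of $C$ and $D$ simultaneously, so we may name them $c_0,c_1,c_2,c_3$. We call $vc_0,\ldots,vc_3$ the \emph{spokes} of $v$.

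\begin{lemma}\label{spokes}
The spokes can be chosen so that no facet of $X$ contains spokes of two different base vertices.
\end{lemma}

\begin{proof}
Call an edge joining two base vertices a base edge. A facet has at most three base vertices, and by Proposition \ref{link}, a base edge lies in exactly two triangles of base vertices. So it shares a facet with at most five base edges, including itself.

The group $\Gamma\cong(\Z/q)^2$ of translations with $x_0=x_3=0$ acts freely on base edges. Let $\Theta\subset\Gamma$ be generated by $(x_1,x_2)=(1,2)$, which adds $1,1,2$ to $y_{01},y_{12},y_{02}$. Since $q$ is odd, $\Theta$ acts freely on base vertices with six orbits, and two vertices of one orbit never lie in a common facet. We treat the orbits one at a time, choosing spokes at a representative $v$ and transporting them by $\Theta$.

The stabilizer of $v$ in $\Gamma$ is a complement of $\Theta$. So it moves any initial choice to $q$ choices, in which each of the four spokes runs through $q$ distinct $\Theta$-orbits. The spokes chosen earlier form at most $20$ orbits, and hence forbid at most $100$ orbits. Then at most $400$ of the $q$ choices are excluded.
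\end{proof}

Fix such a choice. The \emph{modification at a base vertex $v$} consists of two steps.
\begin{enumerate}
\item Stellarly subdivide the edge $vc_1$ and then the edge $vc_2$, with new vertices $c_1^*,c_2^*$ belonging to $v$ alone. In the link of $v$, this merely renames $c_1,c_2$ as $c_1^*,c_2^*$. We rename them in $T_p,A_p,B_p,E_p,V_p'$ as well.
\item For each $p$, put $e=vw_p$, and replace $e\star A_p$ with the rest of the boundary of the 5-ball $e\star B_p$, that is, with
\[
(\partial e\star B_p)\cup(e\star E_p).
\]
\end{enumerate}
The purpose of (1) is to make the diagonals $c_1^*d_{1+p}$ and $c_2^*d_{2+p}$ new edges. Indeed, $c_id_j$ is not an edge of $\lk_X(v)$ if $j-i\equiv2\pmod4$, so they are absent after (1), and they are distinct for distinct $p$. Hence $e\star B_p$ meets the complex to which it is added exactly in $e\star A_p$.

The modification at $v$ alters only facets containing a spoke of $v$. Each simplex that it deletes lies only in such facets, and each simplex that it adds contains $c_1^*$ or $c_2^*$. Then by Lemma \ref{spokes}, the modifications at the $6q$ base vertices can all be performed, and their order does not matter. Let $M_q$ be the resulting simplicial complex. It has $24q$ vertices.

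\begin{proposition}\label{manifold}
The complex $M_q$ is a closed combinatorial 4-manifold.
\end{proposition}

\begin{proof}
We first show that the modification at $v$ preserves the PL type of the link of any vertex $x$ other than $v$ and the $w_p$. This is clear for step (1). Step (2) affects $x$ only if $x$ is a vertex of $A_p$, and then $\lk_{A_p}(x)$ is an arc. So the 3-ball $e\star\lk_{A_p}(x)$ is replaced with the closure of its complement in the 3-sphere $\partial(e\star\lk_{B_p}(x))$, which is a 3-ball with the same boundary.

A new vertex subdivides an edge whose link is a 2-sphere. So its link is a 3-sphere when it is created, and remains one.

Let $v$ be a base vertex, and perform the modification at $v$ first. In the link of $v$, it replaces each $w_p\star T_p$ with $V_p'$. By Lemma \ref{meridian}, $V_p'$ and $V_p$ are solid tori with the same meridian, so the link becomes PL homeomorphic to $C\star D$. The other modifications preserve this.

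Let $w$ be a vertex of $X$ which is not a base vertex, and perform first the modifications at its $q$ neighbors $v$ of the same color. By Proposition \ref{link} applied to $w$, the link of $w$ is obtained from a 3-sphere by replacing solid tori $U_v$ with the cones $v\star\partial U_v$. Write $w=w_p$ in the link of $v$, so that $\partial U_v=\lk_X(vw)=T_p$. The essential 4-cycles of Lemma \ref{meridian} are null-homotopic in $U_v$ by Lemma \ref{solid torus}, so they are meridians of $U_v$ too. Now the modification at $v$ changes the link of $w$ only inside $v\star\partial U_v$. Step (1) divides this cone into the cone on the renamed $T_p$ and two 3-balls, attached successively along boundary discs. Step (2) replaces the smaller cone with a copy of $V_p'$, with $v$ in place of $w_p$. So $v\star\partial U_v$ is replaced with a solid torus having the same meridian as $U_v$, and the link of $w$ becomes a 3-sphere. Again the other modifications preserve this.
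\end{proof}

Let $f_i$ denote the number of $i$-simplices. For a triangulated closed 4-manifold, the Dehn--Sommerville relations read
\begin{equation}\label{DS}
2f_3=5f_4,\qquad3f_2=2f_1+5f_4,\qquad\chi=f_0-\tfrac13f_1+\tfrac16f_4.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X'$ be the subdivision of $X$ given by all steps (1), and let $\widehat X$ be the union of $X'$ and all the balls $e\star B_p$. Each ball is attached along a contractible subcomplex, so $\widehat X\simeq X$. The simplices of $\widehat X$ missing from $M_q$ are the $e\sqcup\tau$ with $\tau\in B_p-E_p$. Since $E_p$ contains every vertex of $B_p$, they have dimension at least three. So $M_q$ and $\widehat X$ have the same 2-skeleton, and $M_q$ is simply-connected by Lemma \ref{pi1}.

It remains to follow the quantity $f_0-\frac13f_1+\frac16f_4$. For $X$, it is $12q-18q^2+8q^3$. Subdividing an edge whose link is a 2-sphere with $\nu$ vertices adds $(1,\nu+1,2\nu-4)$ to $(f_0,f_1,f_4)$, and leaves the quantity unchanged. Each of the $6q^2$ replacements in (2) adds two edges and exchanges $8$ facets for $14$, so it contributes $\frac13$. Then by Proposition \ref{manifold} and \eqref{DS},
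\[
\chi(M_q)=8q^3-16q^2+12q,
\]
and $\beta_2(M_q)=\chi(M_q)-2$ is as stated.
\end{proof}

The number $\chi(M_q)$ is also the Euler characteristic of a smooth surface of degree $2q$ in $\CP^3$. We have not proved that the two are homeomorphic.

\begin{proof}[Proof of Corollary \ref{faces}]
For $d\ge5$, the manifold $M_q\otimes\partial\Delta^{d-3}$ has $24(d-2)q$ vertices and $\beta_2\ge\beta_2(M_q)$. Subdividing a facet adds one vertex, so all large values of $n$ are covered, and the first assertion follows. By \eqref{DS}, $f_i(M_q)$ has order $q^3$ for $i=2,3,4$. The upper bounds follow from $f_2\le\binom n3$ and \eqref{DS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minimal}]
The lower bound follows from $2g\le\binom n3$. Subtracting from a large integer $h$ the largest $\beta_2(M_q)\le h$ leaves $O(h^{2/3})$. So we can write
\[
g=g_0+\beta_2(M_{q_1})+\cdots+\beta_2(M_{q_j})
\]
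with $g_0\ge1$ bounded and $q_1+\cdots+q_j=O(g^{1/3})$. Take the simplicial connected sum of the $M_{q_i}\#\overline{M_{q_i}}$ and $g_0$ copies of a fixed combinatorial $\CP^2\#\overline{\CP^2}$. It has $O(g^{1/3})$ vertices, and its intersection form is odd of rank $2g$ and signature zero, hence is $g\langle1\rangle\oplus g\langle-1\rangle$. By Freedman \cite{F}, simply-connected closed PL 4-manifolds with isomorphic intersection forms are homeomorphic.
\end{proof}

\section{Proof of Theorem \ref{higher}}\label{proof higher}

In this section, we put $r=k+1$, and construct a homology manifold as the nerve of a cover of a punctured box in $\R^r$ by slabs. Recording a region by the slabs containing it goes back to de Bruijn \cite{dB}, and near a puncture our complex resembles the manifolds with boundary of Klee and Novik \cite{KN1}.

We say that $a\in\Z^r$ \emph{separates} $t,t'\in\R^r$ if there is an integer strictly between $a\cdot t$ and $a\cdot t'$. The normals of the slabs are chosen by random sampling, as for $\varepsilon$-nets \cite{HW}.

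\begin{lemma}\label{normals}
There are $m\ge r+3$ and $l_1,\ldots,l_m\in\Z^r$ such that:
\begin{enumerate}
\item any $r$ of them are linearly independent;
\item if $t,t'\in\R^r-\Z^r$, and $l_j\cdot t$ and $l_j\cdot t'$ are distinct integers for some $j$, then at least $r+1$ of the $l_i$ separate $t,t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=\{-N,\ldots,N\}^r$ with $N$ large. Call a pair $t,t'\in\R^r-\Z^r$ admissible if $l\cdot t$ and $l\cdot t'$ are distinct integers for some $l\in Q$. Let $S(t,t')$ be the set of vectors in $Q$ separating $t,t'$. We first bound its size from below.

The sets $\Lambda=\{a\in\Z^r\mid a\cdot t\in\Z\}$ and $\Lambda'=\{a\in\Z^r\mid a\cdot t'\in\Z\}$ are proper subgroups, so some $u\in\{0,1\}^r$ lies in neither. We claim that no cube $a+\{0,\ldots,4\}^r$ is contained in $\Lambda\cup\Lambda'$. Otherwise $a,a+u,a+2u,a+3u$ lie alternately in $\Lambda$ and $\Lambda'$, which gives $2u,2a\in\Lambda\cap\Lambda'$. The same applies with $a+e_i$ in place of $a$ for each standard basis vector $e_i$, so $2\Z^r\subset\Lambda\cap\Lambda'$. Then the points of the cube congruent to $u$ modulo $2$ lie in neither subgroup, a contradiction.

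The box $Q\cap(l-Q)$ has at least $N+1$ points on each side, so it contains at least $\lfloor N/5\rfloor^r$ vectors $a\notin\Lambda\cup\Lambda'$. For these we have
\[
\lfloor a\cdot t\rfloor+\lfloor(l-a)\cdot t\rfloor=l\cdot t-1\ne l\cdot t'-1=\lfloor a\cdot t'\rfloor+\lfloor(l-a)\cdot t'\rfloor,
\]
so $a$ or $l-a$ separates $t,t'$. Hence $|S(t,t')|\ge c|Q|$ for all admissible pairs, where $c>0$ depends only on $r$.

Translating both points by a lattice vector, we may assume $t\in[0,1]^r$. Then $S(t,t')$ is determined by the position of $(t,t')\in\R^{2r}$ relative to the hyperplanes $a\cdot t=x$ and $a\cdot t'=x$, for $a\in Q$ and integers $|x|\le rN+1$. So the number of these sets is bounded by a polynomial in $N$.

Now choose $m=\lceil(\log N)^2\rceil$ vectors of $Q$ uniformly and independently. A given $S(t,t')$ contains at most $r$ of them with probability at most $m^r(1-c)^{m-r}$, and (1) fails with probability at most $rm^r/(2N+1)$. Thus the probability that (1) or (2) fails tends to zero as $N\to\infty$.
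\end{proof}

Fix such vectors, and fix $\delta>0$ with $\delta|l_i|<\frac12$ for all $i$. For a positive integer $q$, let $U=(\frac12,q+\frac12)^r$, and let $\Omega$ be the complement in $U$ of the closed $\delta$-balls $B_z$ around its $q^r$ lattice points $z$. Given $\eta\in\R^m$, the \emph{walls} of color $i$ are the hyperplanes $l_i\cdot t=x+\eta_i$ for $x\in\Z$, and the \emph{slabs} of color $i$ are the open regions between consecutive walls of that color.

\begin{lemma}\label{walls}
We can choose $\eta$ so that:
\begin{enumerate}
\item no point lies on walls of $r+1$ colors;
\item the intersection of $\partial B_z$ with one or more slabs is empty or contractible;
\item any two points of $\Omega$ on different walls of one color are strictly separated by walls of at least $r+1$ colors.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (1) holds if $1,\eta_1,\ldots,\eta_m$ are linearly independent over $\mathbb Q$, so it suffices to prove (2) and (3) for all small $\eta$. For $\eta=0$, the walls meet $\partial B_z$ in $m$ great spheres, and the sets in (2) are intersections of open hemispheres. These great spheres are transverse by Lemma \ref{normals} (1), so their arrangement changes only by an isotopy for small $\eta$. This proves (2). If (3) failed for a sequence $\eta\to0$, then a subsequence of the offending pairs would converge to a pair in $\overline\Omega$ as in Lemma \ref{normals} (2). Since strict separation is an open condition, this is impossible.
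\end{proof}

Let $W$ be the nerve of the cover of $\Omega$ by its non-empty intersections with slabs. It is pure of dimension $m-1$, and it has $O(q)$ vertices.

\begin{proposition}\label{nerve}
The complex $W$ is homotopy equivalent to a wedge of $q^r$ spheres of dimension $r-1$. The link of each non-empty simplex which is not a facet is contractible or is the boundary of a cross-polytope, and the link of each vertex is contractible.
\end{proposition}

\begin{proof}
For a non-empty simplex $\sigma$, let $U_\sigma$ be the intersection of $U$ with the slabs in $\sigma$, and put $\Omega_\sigma=U_\sigma\cap\Omega\ne\emptyset$. If the convex set $U_\sigma$ meets $B_z$, then it meets $\partial B_z$. In this case both $U_\sigma\cap B_z$ and $U_\sigma\cap\partial B_z$ are contractible, the latter by Lemma \ref{walls} (2). So $\Omega_\sigma\simeq U_\sigma$ is contractible, and the nerve theorem gives $W\simeq\Omega$. This is the first assertion.

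Let $J\ne\emptyset$ be the set of colors missing from $\sigma$, and let $Y_J$ be the set of points lying on a wall of each color in $J$. The link of $\sigma$ is the nerve of the cover of $\Omega_\sigma-Y_J$ by the sets $\Omega_{\sigma\sqcup v}$. So it is contractible if $\Omega_\sigma\cap Y_J=\emptyset$. By Lemma \ref{walls} (1), this happens whenever $|J|>r$, and in particular when $\sigma$ is a vertex.

Suppose $\Omega_\sigma\cap Y_J\ne\emptyset$, so that $|J|\le r$. Two points of $\Omega_\sigma$ can be separated only by walls with colors in $J$. Then by Lemma \ref{walls} (3), exactly one wall of each color in $J$ meets $\Omega_\sigma$. These walls are transverse and have a common point in the open set $\Omega_\sigma$. So all $2^{|J|}$ choices of sides occur, and the link is the boundary of a cross-polytope.
\end{proof}

We use two known theorems. First, suppose that the integral local homology of a finite complex at every point is that of $\R^{d+1}$ or is trivial. By Mitchell \cite{M}, the set of points of the second kind, called the boundary, is empty or a closed homology $d$-manifold. Second, by Edwards \cite{E}, a simplicial complex which is a closed homology $d$-manifold with $d\ge5$ and has simply-connected vertex links is a topological manifold.

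\begin{proof}[Proof of Theorem \ref{higher}]
Put $d_0(k)=m$. For $d\ge m$, let $j=d-m+2\ge2$. By Proposition \ref{nerve}, the first theorem applies to $W$ and to the prism $W\otimes\Delta^j$. So
\[
M=(\partial W\otimes\Delta^j)\cup(W\otimes\partial\Delta^j)
\]
is a closed connected homology $d$-manifold with $O(q)$ vertices. The link of a vertex of $M$ over a vertex $v$ of $W$ is homeomorphic to
\[
(\lk_{\partial W}(v)\star\Delta^{j-1})\cup(\lk_W(v)\star\partial\Delta^{j-1}).
\]
Both pieces are contractible, and their intersection is a join of two non-empty complexes, hence connected. So this link is simply-connected, and $M$ is a topological manifold. Since $W$ is a retract of $M$, we get $\beta_k(M)\ge q^{k+1}$. Subdividing facets, we obtain $b_k(d,n)=\Theta(n^{k+1})$.
\end{proof}

\end{document}
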